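\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\Hilb}{Hilb}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\adj}{adj}
\newcommand{\m}{\mathfrak m}\newcommand{\fa}{\mathfrak a}
\newcommand{\sO}{\mathcal O}\newcommand{\sI}{\mathcal I}
\newcommand{\A}{\mathbb A}\newcommand{\pp}{\mathbb P}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title{Truncations, linkage and the irreducibility of Hilbert schemes of points in three-space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove that the punctual Hilbert scheme $\Hilb^d(\A^3,0)$ is irreducible for $d\le 17$. It is known to be reducible for $d=18$, so this determines the first reducible case and solves a problem posed by Jelisiejew. We also prove that $\Hilb^d(\A^3)$ is irreducible for $d\le 26$, and that an Artinian quotient of $\mathbb C[[x,y,z]]$ of any length is smoothable if it satisfies a relation of order at most two. The proofs describe Artinian algebras as truncations of surface singularities and count their parameters by linkage.

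\noindent{\bf AMS Subject Classification.} 14C05, 13D10, 13C40, 14J17.

\noindent{\bf Keywords.} Hilbert scheme, Artinian algebra, smoothable, curvilinear, truncation, linkage, adjoint ideal.
\end{abstract}

\section{Introduction}
Let $k=\mathbb C$, let $H^d=\Hilb^d(\A^3)$, and let $H^d_0\subset H^d$ parametrize the ideals of colength $d$ in $R=k[[x,y,z]]$. Our main aim is to find the least $d$ for which $H_0^d$ is reducible. This is Problem~III in Jelisiejew's list \cite{J}. The curvilinear algebras, those isomorphic to $k[z]/(z^d)$, form an irreducible open subset of $H_0^d$ of dimension $2d-2$. Jelisiejew and Keneshlou \cite{JK} proved that it is dense for $d\le11$. Iarrobino's compressed algebras with Hilbert function $(1,3,6,6,2)$ show that it is not dense for $d=18$ (\cite{I}, cf.\ \cite{J}).

The corresponding question for $H^d$ goes back to Fogarty \cite{F}. Here irreducibility means that every subscheme of length $d$ is smoothable. It holds for $d\le 11$ \cite{DJNT} and fails for $d\ge78$ \cite{I}. Graffeo and Lella \cite{GL} report that Micha{\l}ek has recently presented AI-assisted proofs for $12\le d\le21$, and that nothing is known for $21<d<78$. We have not seen those proofs, and we use none of the known cases.

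We start from two ideas of Kleppe \cite{K}. The first is to study an Artinian algebra through an algebra $B$ of positive dimension of which it is a truncation. The truncations of a fixed $B$ form a Grassmannian (\cite{K}, Prop.~4). The second is to compare the dimensions of linked families (\cite{K}, Thm.~24). We use both without a grading, taking $B=R/(f)$ for a general element $f$ of the ideal. The consecutive powers of the maximal ideal are replaced by the integral closure and the adjoint of the ideal. In Section~2 we show that a non-smoothable algebra of minimal length is necessarily a truncation in this sense, and that it moves in a large family. The first consequence has no restriction on the length.

\begin{theorem}\label{T1}
If an ideal $I\subset R$ of finite colength contains an element of order at most two, then $R/I$ is smoothable.
\end{theorem}

Order two cannot be replaced by order three (Example~\ref{sharp}). In Section~3 we treat ideals of higher order and small colength.

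\begin{theorem}\label{T2}
$\Hilb^d(\A^3)$ is irreducible for $d\le 26$.
\end{theorem}

The range $27\le d\le77$ remains open. For the punctual Hilbert scheme, Section~4 gives the exact answer.

\begin{theorem}\label{T3}
$\Hilb^d(\A^3,0)$ is irreducible of dimension $2d-2$ for $d\le17$. Hence the least $d$ for which it is reducible is $18$.
\end{theorem}

Several other ideas are borrowed. The inductions on the length in Proposition~\ref{min}(iii) and Lemma~\ref{planar} follow Ellingsrud and Lehn \cite{EL}. We move subschemes in the linear systems of Hartshorne \cite{H}, and we use adjoints in the spirit of Lipman \cite{Li}. Deducing punctual irreducibility from a dimension estimate and Gaffney's theorem is the strategy of \cite{JK}. Irreducibility of the Hilbert schemes of a surface with du Val singularities is due to Zheng \cite{Z}, see also \cite{CY}.

\subsection{Preliminaries}
Let $\m$ be the maximal ideal of $R$ or of a quotient of $R$. We write $\ell$ for length, $\mu$ for the minimal number of generators, $\bar I$ for the integral closure of $I$, and $t(I)$ for the dimension of the socle of $R/I$. The order of $I$ is the least order of an element of $I$.

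A \emph{family} is a constructible subset of a Hilbert or Quot scheme. Since $k$ is uncountable, we may bound its dimension by treating each value of the discrete invariants separately. Codimensions in $R$ are computed modulo a high power of $\m$. By Bertini's theorem, a general element of an $\m$-primary ideal defines a normal surface.

Let $Y\subset H_0^d$ be an irreducible family, and consider the pairs $(I,f)$ with $I\in Y$ and $f\in I$ general. Suppose these $f$ lie in a subset of codimension $c$ in $R$, and each occurs with a family of ideals of dimension at most $\delta$. Since $I$ has codimension $d$ in $R$, counting pairs gives
\begin{equation}\label{count}
\dim Y\le \delta+d-c .
\end{equation}

Let $B=R/(f)$ be normal and let $S=\Spec B$. We need two types of surfaces.

(a) $S$ is smooth or du Val. Let $X_0$ be its minimal resolution. Then $K_{X_0}=0$ and the geometric genus is $p=0$.

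(b) $f$ has order three, and the blow-up $S_1$ of $\m$ has at most du Val singularities. Its exceptional divisor $E$ is a plane cubic, and $\omega_{S_1}=\sO(-E)$. Let $X_0$ be the minimal resolution of $S_1$. Omitting pullbacks from the notation, we have $K_{X_0}=-E$, $E^2=-3$, $H^0(K_{X_0})=\m$ and $p=1$.

Let $\fa\subset B$ be $\m$-primary. Blow up base points, say $r$ times, to get $X\to X_0$ on which $L=\fa\sO_X=\sO(-F)$ is invertible. Then $F=F_0+\sum m_iE_i$ and $K_X=K_{X_0}+\sum E_i$. Here $F_0$ comes from $X_0$, the $E_i$ are the total transforms of the new exceptional curves, and $m_i\ge1$. We have $\bar\fa=H^0(L)$, and we put $\adj\fa=H^0(K_X\otimes L)\subset B$. Each centre lies in the fibre over the closed point. So for fixed $F_0$ and $m_i$, the ideal $\bar\fa$ depends on at most $r$ parameters.

Put $e=-F^2$, $q=K_X\cdot F$ and $\nu=K_{X_0}\cdot F_0$. Then
\begin{equation}\label{num}
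e=-F_0^2+\sum m_i^2\ge -F_0^2+r,\qquad q=\nu-\sum m_i\le\nu-r .
\end{equation}
Riemann--Roch on $F$ and the vanishing $H^1(K_X)=H^1(K_X\otimes L)=0$ give
\begin{equation}\label{RR}
\ell(B/\bar\fa)=\frac{e-q}2+p-h^1(L),\qquad \ell(B/\adj\fa)=\frac{e+q}2+p .
\end{equation}

Let $g_1,g_2\in\fa$ be general, so that $\ell(B/(g_1,g_2))=e$. The curve $C=\Spec B/(g_1)$ is reduced and Gorenstein, and its strict transform $\tilde C\subset X$ is its normalization. Since $\tilde C$ is affine, the map $g_1:\sO_X\to L$ shows that $h^1(L)\le p$. Taking residues along $\tilde C$ shows that $\adj\fa$ maps into the conductor $\mathfrak c$ of $\sO_C$. As $\bar\fa\sO_C\subset g_2\sO_{\tilde C}$, we get
\begin{equation}\label{cond}
(\adj\fa)\sO_C\subset\mathfrak c,\qquad \bar\fa\cdot\adj\fa\subset(g_1,g_2).
\end{equation}

Let $P_7$ be generated by the monomials of weight $\ge4$ for the weights $(2,1,1)$ on $(x,y,z)$. Let $P_8$ be generated by those of weight $\ge6$ for the weights $(3,2,1)$. These ideals are integrally closed, of colengths $13$ and $16$, and $\mu(P_8)=8$. Under coordinate changes they move in at most $2$ and $4$ parameters. Indeed the vector fields of negative weight vanishing at the origin are spanned by $y\partial_x,z\partial_x$, respectively by $y\partial_x,z\partial_x,z^2\partial_x,z\partial_y$. The next lemma is the usual description of du Val points (cf.\ \cite{Re}), stated for ideals.

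\begin{lemma}\label{duval}
Let $J\subset\m$ be an ideal containing an element with an isolated singularity, but no element of type (a). Then $J\subset\m^3$, or $J\subset P_7$ or $J\subset P_8$ in suitable coordinates.
\end{lemma}
\begin{proof}
Clearly $J\subset\m^2$. Suppose $J\not\subset\m^3$. The quadratic part of a general element has rank one, since otherwise we have an $A_n$ point. So all quadratic parts are multiples of one square. Write a general element as $f=x^2+g(y,z)$. Then $J$ is generated by $f$ and elements $ax+b$, where $a,b\in k[[y,z]]$ have orders at least $2$ and $3$. Completing the square, $f+\epsilon(ax+b)$ becomes $x^2+g_\epsilon$ with $g_\epsilon=g+\epsilon b-\epsilon^2a^2/4$.

If $g$ and all $b$ have order at least four, then $J\subset P_7$. Otherwise a general $g_\epsilon$ is a reduced triple point which is not simple. Such a curve has a single tangent, and if this tangent is $y=0$, its equation lies in $(y,z^2)^3$ (\cite{BHPV}, II.8). Thus the cubic parts of $g$ and the $b$ span a space of cubes, so they are all multiples of one cube $y^3$. Now $g_\epsilon\in(y,z^2)^3$ for general, hence for all, choices of $\epsilon$ and $ax+b$. So $g$, $b$ and $a^2$ have weight at least $6$, and $J\subset P_8$.
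\end{proof}

\begin{lemma}\label{quot}
Fix an $\m$-primary ideal $Q$ and integers $1\le h\le\alpha\le6$. Consider the ideals $I\subset Q$ such that $N=Q/I$ has length $\alpha$ and $\ell(N/lN)=h$ for a general linear form $l$. They form a family of dimension at most $\rho+\eta$, where any applicable line may be used:
\[
\rho=\begin{cases}\alpha-2&\text{always},\\ \alpha-3& h\ge2,\\ -(\alpha-2)^2&h=\alpha-1,\\ -\alpha^2&h=\alpha,\end{cases}
\qquad
\eta=\begin{cases}\alpha\,\mu(Q)&\text{always},\\ \alpha+14h&Q=\m^4,\\ 3\alpha+6h&Q=P_7.\end{cases}
\]
\end{lemma}
\begin{proof}
An ideal $I$ with a basis of $N$ amounts to three commuting nilpotent $\alpha\times\alpha$ matrices and a surjection from $Q$ onto the module they define. It suffices to show that the triples depend on at most $\alpha^2+\rho$ parameters and that $\dim\Hom(Q,N)\le\eta$.

For $\alpha\le 6$ the variety of commuting nilpotent triples is irreducible of dimension $\alpha^2+\alpha-2$, by Ngo and \v Sivic \cite{NS}. The condition $h\ge2$ defines a proper closed subset. If $h=\alpha-1$, all matrices in the span have rank at most one, so they share an image or a kernel. This leaves $4(\alpha-1)$ parameters. If $h=\alpha$, the matrices are zero.

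The first value of $\eta$ is clear. The ideals $\m^4$ and $P_7$ are preserved by $z\mapsto z+ax+by$, so we may assume $l=z$. They are also preserved by scaling $x$ and $y$. Letting the matrices of $x$ and $y$ tend to zero, semicontinuity gives
\[\dim\Hom_R(Q,N)\le\dim\Hom_{k[[z]]}(Q/(x,y)Q,\,N).\]
Listing monomials, we find that $Q/(x,y)Q$ is $k[[z]]\oplus k^{14}$ for $Q=\m^4$, and is $k[[z]]\oplus(k[z]/z^2)^2\oplus k^6$ for $Q=P_7$.
\end{proof}

\section{Non-smoothable algebras of minimal length.}
In this section $\mathcal U$ is either the class of all finite subschemes of $\A^3$, or the class of those whose ideal has order at most two at every point. Both classes are open in $H^d$ and closed under taking subschemes. Suppose $\mathcal U$ has a non-smoothable member, and let $d$ be the least length of one. The non-smoothable members of length $d$ form an open set $V\subset H^d$. Each is supported at a single point, because a disjoint union of smoothable schemes is smoothable.

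\begin{proposition}\label{min}
Let $I\in V\cap H^d_0$.

(i) We have $I:\m\subset\bar I$.

(ii) If $f\in I$ is of type (a) or (b) and $\fa=I/(f)$, then $\adj\fa\subset\fa$.

(iii) There is an irreducible family $Y\subset V\cap H^d_0$, on which $t=t(I)$ is constant, such that $\dim Y\ge3d-2t-4$.
\end{proposition}
\begin{proof}
(i) Suppose $s\in(I:\m)\setminus\bar I$. Note that $s\in\m$ since $d>1$. By the valuative criterion there is a local homomorphism $\gamma:R\to k[[u]]$ such that $\gamma(s)$ has smaller order than every element of $\gamma(I)$. Put $I^-=I+(s)$. The map
\[I^-R[[u]]\to k[[u]],\qquad a\mapsto\gamma(a)/\gamma(s),\]
is surjective. Its kernel defines a flat deformation of $R/I$ whose generic fibre is the disjoint union of $\Spec R/I^-$ and a point. This contradicts the openness of $V$.

(ii) Let $C$ be as in \eqref{cond}, and put $\fa_C=\fa\sO_C$. Suppose that an element $\lambda$ of the fractional ideal $\fa_C^{-1}$ has a pole on a branch of $\tilde C$. The map $1+u\lambda:\fa_C[[u]]\to\sO_C[[u]]$ is injective modulo $u$, so its cokernel is a flat deformation of $R/I$. The generic fibre contains a point of that branch with $\lambda=-1/u$. There $C$ is smooth, so the fibre is curvilinear at this point. Hence the fibre is either curvilinear or disconnected, again a contradiction. So $\fa_C^{-1}\subset\sO_{\tilde C}$. As $C$ is Gorenstein, $\fa_C=(\fa_C^{-1})^{-1}\supset\mathfrak c$, and \eqref{cond} gives (ii).

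(iii) Take a general point of a component of $V$, translated to the origin, with ideal $I$. Choose $I^-\supset I$ of colength $d-1$. The sequence $0\to k\to R/I\to R/I^-\to0$ gives $t(I^-)\le t-1+3$. Let
\[0\to R^{t(I^-)}\to R^{b_2}\to R^{b_1}\to I^-\to0\]
be the minimal resolution, so that $b_1-b_2+t(I^-)=1$.

By minimality of $d$, the point $I^-$ lies on the smoothable component $T$ of $H^{d-1}$, of dimension $3d-3$. Let $\sI$ be the universal ideal on $T\times\A^3$. Since $\sI$ is flat over $T$, the presentation of $I^-$ lifts to one of $\sI$ near $(I^-,0)$. So $\pp(\sI)$ is locally cut out in $T\times\A^3\times\pp^{b_1-1}$ by $b_2$ equations. At the point given by the quotient $I^-\to I^-/I$, its dimension is therefore at least
\[3d+b_1-1-b_2=3d-t(I^-)\ge 3d-t-2.\]
Taking kernels defines a morphism $\pp(\sI)\to H^d$. Its fibre over $I$ injects into the projective space of the socle of $R/I$, of dimension $t-1$. Hence $\dim_IH^d\ge3d-2t-1$. Subtracting the three parameters of translation gives (iii).
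\end{proof}

On a surface of type (b) we have $\m\bar\fa\subset\adj\fa$. So by (ii), $\fa$ is given by a subspace of the vector space $\bar\fa/\adj\fa$. If $B$ is a cubic cone and $\bar\fa=\m^j$, then $\adj\fa=\m^{j+1}$, and these are exactly the truncations of \cite{K}, Prop.~4. We now show that they have too few parameters.

\begin{proposition}\label{trunc}
Let $Y$ be as in Proposition~\ref{min}(iii). A general element $f$ of a general $I\in Y$ is neither of type (a) nor of type (b).
\end{proposition}
\begin{proof}
Put $\fa=I/(f)$ and $\alpha=\ell(\bar\fa/\fa)$. Proposition~\ref{min}(i) gives $1\le t\le\alpha$. In type (a) we have $K_X\ge0$, so $\bar\fa\subset\adj\fa\subset\fa$, a contradiction.

In type (b), put $n=\ell(\bar\fa/\adj\fa)$. By \eqref{RR}, $n=q+h^1(L)$. We claim that $n\le\nu$. For $r\ge1$ this follows from \eqref{num} and $h^1(L)\le1$. Let $r=0$. Then $H^1(L(-E))=0$ and $\omega_E=\sO_E$, so $H^1(L)$ is dual to $H^0(L^{-1}|_E)$. Multiplication by a general section of $L$ embeds this space in $H^0(\sO_E)=k$. That section vanishes somewhere on $E$, so $h^1(L)=0$. This proves the claim.

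The intersection form is negative definite, so $n^2\le\nu^2\le E^2F_0^2=-3F_0^2$. By \eqref{num} and \eqref{RR},
\[2(d-\alpha)=e-n+2-h^1(L)\ge r+n^2/3-n+1 .\]
Thus $\dim Y\ge3d-2\alpha-4\ge d+r+n^2/3-n-3$.

On the other hand, for fixed $f$ the ideal $\fa$ is determined by $\bar\fa$ and a point of a Grassmannian of dimension $\alpha(n-\alpha)\le n^2/4$. As $\m^3$ has codimension $10$, \eqref{count} gives $\dim Y\le r+n^2/4+d-10$. Hence $n^2-12n+84\le0$, which is impossible.
\end{proof}

For worse double points we project to a plane.

\begin{lemma}\label{planar}
The submodules $M\subset k[[y,z]]^2$ of colength $d$ whose quotient has socle of dimension $i$ form a family of dimension at most $2d-i(i+1)/2$.
\end{lemma}
\begin{proof}
We use induction on $d$, the case $d=0$ being trivial. The module $M'=M:(y,z)$ has colength $d-i$. If its quotient has socle of dimension $j$, the minimal resolution shows that $\mu(M')=j+2$. Now $M$ is given by a subspace of codimension $i$ in $M'/(y,z)M'$. The number of parameters is at most
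\[2(d-i)-\frac{j(j+1)}2+i(j+2-i)=2d-\frac{i(i+1)}2-\frac{(i-j)(i-j-1)}2 ,\]
and $(i-j)(i-j-1)\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Suppose the theorem is false, and take $Y$ for the second class $\mathcal U$. By Proposition~\ref{trunc}, a general $f$ has order two and its quadratic part has rank one. Such $f$ have codimension $7$ in $R$. After a linear change of coordinates, $R/(f)$ is free of rank two over $k[[y,z]]$. The socle of $R/I$ over this ring has dimension at least $t$. Lemma~\ref{planar} and \eqref{count} give
\[3d-2t-4\le\dim Y\le3d-t(t+1)/2-7 .\]
So $t^2-3t+6\le0$, which is impossible.
\end{proof}

\begin{corollary}
If $S\subset\A^3$ is an irreducible surface whose singularities are isolated double points, then $\Hilb^d(S)$ is irreducible for all $d$.
\end{corollary}
\begin{proof}
By Theorem~\ref{T1}, $\Hilb^d(S)$ is, as a set, the zero locus of a section of a rank $d$ bundle on the smoothable component of $H^d$. So its components have dimension at least $2d$. The subschemes of the smooth locus form an irreducible open set of dimension $2d$ \cite{F}. By Lemma~\ref{planar} its complement has dimension less than $2d$.
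\end{proof}

\begin{example}\label{sharp}\normalfont
There are non-smoothable ideals of order three. Give $x,y,z$ the weights $3,1,1$, let $f=x^3+(\text{terms of weight}\ge10)$, and filter $B=R/(f)$ by weight. For large $j$, the module $M=B_{\ge j}/B_{\ge j+3}$ has length $9j-9$ and is killed by $x$ and by $(y,z)^3$. Take $j$ divisible by $4$ and put $a=3j/4$. Then $M$ contains free $k[y,z]/(y,z)^3$-modules of rank $a$: take as generators $a$ of the monomials $x^iy^{3l}z^m$ of weight $j$ with $i\le2$. These free submodules form a family of dimension
\[a(9j-9)-6a^2=27j^2/8+O(j).\]
They give ideals of colength $d=3j^2/2+O(j)$. The codimension of the set of these $f$ does not depend on $j$. Counting pairs $(I,f)$, we get a family in $H^d_0$ of dimension at least $d+27j^2/8+O(j)$. This exceeds $3d$ for large $j$.
\end{example}

\section{Families of algebras of length at most 26.}
We now deal with the ideals not covered by Section~2. Each lies in one of a few explicit ideals of colength at least $20$.

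\begin{lemma}\label{cores}
Let $I$ be $\m$-primary of order three, and suppose that its general element is not of type (b). Then $\bar I$ is contained in an ideal $Q$ of one of the following kinds.

(i) $\ell(R/Q)=20$, $\mu(Q)=10$, and $Q$ depends on two parameters.

(ii) $\ell(R/Q)=22$, $\mu(Q)\le13$, and $Q$ depends on at most five parameters.
\end{lemma}
\begin{proof}
Blow up $\m$ in $\Spec R$, with exceptional plane $P$, and write $I\sO=J\cdot\sO(-3P)$. The zero locus of $J$ has codimension at least two, and $S_1$ is a general member of the linear system defined by $J$.

Suppose $S_1$ is singular along a curve. By Bertini's theorem the curve is fixed, and all members are singular along it. It is a multiple component of the cubic $S_1\cap P$, hence a line, say $x=0$. Then $I$ lies in the ideal $Q$ of elements of weight $\ge5$ for the weights $(2,1,1)$. This ideal is integrally closed, has colength $22$ and $13$ generators, and depends only on the line.

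Otherwise $S_1$ is normal and has a point which is not du Val. Such points form the zero locus of the adjoint ideal of $S_1$ (\cite{La}, Prop.~9.3.48). On a log resolution of $J$, a general member pulls back to the fixed divisor plus a smooth one. So this adjoint ideal is the multiplier ideal of $J$, and depends only on $J$. Hence there is a fixed point $o\in P$ at which Lemma~\ref{duval} applies to $J$. Take $o=(0:0:1)$, with local coordinates $x/z,y/z,z$ and maximal ideal $\mathfrak n$.

If $J\subset\mathfrak n^3$, then $I\subset Q=(x,y,z^2)^3$. This ideal is integrally closed, and we are in case (i).

If not, then $J$ and $\bar J$ lie in $P_7$ or $P_8$ for some coordinates $u,v,w$ at $o$. Both of these ideals lie in
\[\mathfrak b=(u^2,v^3)+u\,\mathfrak n^2+\mathfrak n^4 .\]
The ideal $\mathfrak b$ has colength $12$. It depends only on $o$ and a flag in $\mathfrak n/\mathfrak n^2$, that is, on five parameters. Put $Q=\{g\in\m^3: g/z^3\in\mathfrak b\}$, so that $\bar I\subset Q$. The map $\m^3\to\sO_o/\mathfrak n^4$, $g\mapsto g/z^3$, is surjective, so $\ell(R/Q)=22$. The ideal $Q$ has order three and contains $(x,y)^4$. Modulo a general linear form $l$ it therefore has at most $4$ generators and colength at most $9$. Since $(Q\cap lR)/lQ\simeq(Q:l)/Q$ has length $\ell(R/(Q,l))$, we get $\mu(Q)\le4+9$.
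\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Let $\mathcal U$ be the class of all finite subschemes, suppose $d\le26$, and take $Y$ as in Proposition~\ref{min}(iii). Let $I\in Y$ be general. By Theorem~\ref{T1}, Proposition~\ref{trunc} and Lemma~\ref{cores}, we have $\bar I\subset Q$, where $Q=\m^4$ or $Q$ is as in Lemma~\ref{cores}. Define $\alpha$ and $h$ as in Lemma~\ref{quot}. By Proposition~\ref{min}(i) the socle of $R/I$ lies in $Q/I$, so $1\le t\le h\le\alpha\le6$. Hence
\[\Delta:=3d-2h-4-\dim Y\le0 .\]
We use Lemma~\ref{quot} to show that $\Delta>0$ in every case.

Let $Q=\m^4$. Then $d=20+\alpha$ and $\Delta\ge56+2\alpha-16h-\rho$. This gives
\[
\begin{array}{c|c|c|c|c}
\text{case}&h\le3&h=\alpha&h=\alpha-1\ge4&(\alpha,h)=(6,4)\\ \hline
\Delta\ge&10+\alpha&(\alpha-7)^2+7&\alpha^2-18\alpha+76\ge4&1
\end{array}
\]

Let $Q$ be as in Lemma~\ref{cores}(i). Then $d=20+\alpha$ and $\dim Y\le2+10\alpha+\rho$, so $\Delta\ge54-7\alpha-2h-\rho$. For $\alpha\le5$ this is at least $56-10\alpha>0$. For $\alpha=6$ it equals $12-2h-\rho$. Here we may take $\rho=4$ if $h=1$, $\rho=3$ if $2\le h\le4$, and $\rho\le-16$ if $h\ge5$. So again $\Delta>0$.

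Let $Q$ be as in Lemma~\ref{cores}(ii). Then $d=22+\alpha$ with $\alpha\le4$, and $\dim Y\le5+13\alpha+\alpha-2$. So $\Delta\ge59-13\alpha>0$.
\end{proof}

\section{Families of local algebras of length at most 17.}
In this section we bound the dimension of arbitrary families in $H_0^d$, by comparing them with their linked families. The complete intersections used for linking are special inside the linked ideal. The next lemma measures how special they are.

\begin{lemma}\label{link}
Let $B$ be of type (a) or (b), let $\fa\subset B$ have colength $d\ge1$, and put $v=\ell((\fa+\adj\fa)/\adj\fa)$. Let $g_1,g_2\in\fa$ be general, and let $\fa'=(g_1,g_2):\fa$, an ideal of colength $d'=e-d$. Fix $\fa'$ and the discrete invariants of $\fa$. Then the pairs $(g_1,g_2)$ which arise in this way have codimension at least $e-\nu+2v-2p$ in $B^2$. Each of them determines $\fa$.
\end{lemma}
\begin{proof}
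Duality in the Gorenstein ring $B/(g_1,g_2)$ gives the colength of $\fa'$, and also $\fa=(g_1,g_2):\fa'$. Both $g_i$ lie in $\fa'\cap\bar\fa$. By \eqref{cond} this ideal is contained in $(g_1,g_2):(\fa+\adj\fa)$. By duality and \eqref{RR}, the latter has colength
\[e-\ell(B/(\fa+\adj\fa))=\frac{e-q}2-p+v .\]
As $\bar\fa$ depends on at most $r$ parameters, the codimension is at least $e-q-2p+2v-r$. Now use \eqref{num}.
\end{proof}

\begin{corollary}\label{dv}
On a fixed surface of type (a), a family of ideals of colength $d$ has dimension at most $d$. If $Y\subset H_0^d$ is a family of ideals whose general elements are of type (a), then $\dim Y\le2d-1$. If these ideals have order two, then $\dim Y\le2d-4$.
\end{corollary}
\begin{proof}
We prove the first statement by induction, starting from $d=0$. Here $p=\nu=0$, so $q\le-r$ and $d\ge\ell(B/\bar\fa)=(e-q)/2$. If $d'\ge d$, then $r=0$ and $\fa=\bar\fa$ is determined by $F_0$. Otherwise the links form a family of dimension at most $d'$. If the given family has dimension $\delta$, counting the triples $(\fa,g_1,g_2)$ by Lemma~\ref{link} gives $\delta-2d\le d'-e=-d$. The other two statements follow from \eqref{count} with $c=1$ and $c=4$.
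\end{proof}

\begin{proposition}\label{upper}
For $d\le17$, every family $Y\subset H_0^d$ of ideals contained in $\m^2$ has dimension at most $2d-3$.
\end{proposition}
\begin{proof}
We may assume that $Y$ is irreducible. Let $I\in Y$ be general. By Corollary~\ref{dv} and Lemma~\ref{duval}, we may assume that $I$ lies in $\m^3$, or in $P_7$ or $P_8$ for some coordinates.

\medskip\noindent\emph{Case 1: $I$ lies in $P_7$ or $P_8$.}
If $I\subset P_8$, then $\ell(P_8/I)\le1$ and $\dim Y\le4+7$. If $I\subset P_7$, then $d=13+\alpha$ with $\alpha\le4$, and we may assume $\alpha\ge1$. Lemma~\ref{quot} gives $\dim Y\le2+\rho+3\alpha+6h$. For $h\le2$ this is at most $4\alpha+12$. For $(\alpha,h)=(3,3),(4,3),(4,4)$ it is $20,28,22$. All these values are below $2d-3=23+2\alpha$.

\medskip
From now on $I\subset\m^3$, and $I$ lies in no ideal of the form $P_7$ or $P_8$. Write the Hilbert function of $R/I$ as $(1,3,6,a,\dots)$, and put $b=d-10-a$. Then $a+b\le7$.

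\medskip\noindent\emph{Case 2: $b\le2$.}
Let $W\subset k[X_1,X_2,X_3]$ be the Macaulay inverse system of $I$, and let $W_i$ be its space of leading forms of degree $i$. Then $W$ contains all polynomials of degree at most two, and $\dim W_3=a$.

Suppose that $W$, taken modulo polynomials of degree at most three, has $c$ generators and depends on $\gamma$ parameters. Suppose these generators force $W_3$ to contain a given space of dimension $c+g$. It remains to choose $W_3$, and the cubic terms of the $c$ generators modulo $W_3$. So
\[\dim Y\le\gamma+(a-c-g)(10-a)+c(10-a).\]
This is at most $2d-3$ provided
\[\gamma-2b\le1+(a-4)^2+g(10-a).\]
Minimizing the right side over the integers $a$, we see that it suffices to prove
\begin{equation}\label{need}
\gamma-2b\le 1,\ 7,\ 12,\ 17\qquad\text{for } g=0,\ 1,\ 2,\ 3\text{ respectively}.
\end{equation}

For $b=0$ we have $\gamma=g=0$. For $b=1$ we choose a quartic, up to a scalar, in $g+1$ essential variables. So $\gamma=2,6,14$ for $g=0,1,2$.

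Let the Hilbert function be $(1,3,6,a,1,1)$. Then $c=1$ and the leading form of the generator is a fifth power, which depends on two parameters. Write the generator as $X_3^5+G+\cdots$, where the quartic $G$ matters only modulo $X_3^4$. The forced space is $\langle X_3^3,\partial_1G,\partial_2G\rangle$. If $g=2$, then $\gamma\le2+14$. If $g=1$, some combination of $\partial_1$ and $\partial_2$ maps $G$ into $\langle X_3^3\rangle$, so $\gamma\le2+1+5$. If $g=0$, then $\gamma\le2+2$. So \eqref{need} holds.

Let the Hilbert function be $(1,3,6,a,2)$. We choose a pencil $\langle G_1,G_2\rangle$ of quartics whose first derivatives span a space of dimension $2+g\le a\le5$. If $g=0$, Gotzmann's persistence theorem shows that the pencil is determined by a subscheme of length two in $\pp^2$, so $\gamma\le4$. Assume $g\ge1$.

Suppose the pencil contains a fourth power $G_1=U^4$. Then $g\le2$ and $\gamma\le2+13$. If $g=1$, some derivative of $G_2$ lies in $\langle U^3\rangle$, so $\gamma\le2+2+4$.

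Suppose it contains no fourth power. Write $R_i$ for the forms of degree $i$. The pairs $(l_1,l_2)\in R_1^2$ with $l_1\circ G_1+l_2\circ G_2=0$ form a space $\Lambda$ of dimension $j=4-g$, and $(G_1,G_2)$ is orthogonal to $R_3\Lambda\subset R_4^2$. Any two $k$-independent elements of $\Lambda$ are independent over $R$. Otherwise they are multiples of one constant vector by two independent linear forms. These forms then kill a member of the pencil, which must be a fourth power. Hence $\dim R_3\Lambda=10j$ for $j=1,2$. For $j=3$, the syzygies of a basis of $\Lambda$ form a free module of rank one, whose generator has entries of positive degree. So $\dim R_3\Lambda\ge30-6$. Choosing $\Lambda$, then $(G_1,G_2)$, and dividing by $GL_2$, we get
\[\gamma\le j(6-j)+(30-\dim R_3\Lambda)-4 .\]
Thus $\gamma\le11,14,21$ for $g=1,2,3$, and \eqref{need} holds.

\medskip
In the remaining cases $b\ge3$, so $a\le4$. The cubic parts of the elements of $I$ form a space of dimension $10-a\ge6$. A common factor of these cubics would have to be linear, and would put $I$ inside some $P_7$. So they have no common factor. Let $f,g_1,g_2\in I$ be general, and put $\fa=I/(f)$ and $I'=(f,g_1,g_2):I$. Since $d<20$, Lemma~\ref{cores} shows that $f$ is of type (b). The strict transform $C_1\subset S_1$ of $C$ is the divisor $\operatorname{div}(g_1)-3E$, and $\nu=E\cdot C_1=9$.

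\medskip\noindent\emph{Case 3: $I'\not\subset\m^3$.}
The ideal $(f,g_1,g_2)\subset I'$ is a reduction of $I$, and $P_7$ and $P_8$ are integrally closed. So $I'$ lies in no $P_7$ or $P_8$. By Lemma~\ref{duval}, either $I'=R$ or the general element of $I'$ is of type (a).

Let $Y'$ be the family of these links, and put $\beta=\ell((I'+\m^3)/\m^3)$. If $I'$ has order $2$, $1$ or $0$, then $\beta$ is at least $1$, $4$ or $10$ respectively. In each case Corollary~\ref{dv} gives
\[\dim Y'-2d'-\beta\le-5 .\]

Since $K_X-F\le-4E$, an element of $\fa\cap\adj\fa$ has cubic part proportional to that of $f$. So $v\ge9-a\ge5$. Now count the quadruples $(I,f,g_1,g_2)$. Given $I'$, the element $f$ lies in $I'\cap\m^3$, of codimension $d'+\beta$. Given also $f$, the pair $(g_1,g_2)$ lies in a set of codimension at least $e-1$ by Lemma~\ref{link}, and it determines $I$. Thus
\[\dim Y-3d\le\dim Y'-(d'+\beta)-(e-1).\]
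As $e=d+d'$, we get $\dim Y\le2d-4$.

\medskip\noindent\emph{Case 4: $I'\subset\m^3$.}
We show that $\fa$ is again a truncation. Write $\sI=\fa\sO_{S_1}=\sI_\Xi(-3E)$, where $\Xi$ is a finite scheme supported on $E$, of length $w$ say. Put $Q=H^0(\sI)$ and $Q'=H^0(\sI(-E))$. Clearly $\fa\subset Q$.

On $C$ we have $g_2\fa_C^{-1}=I'\sO_C\subset\m^3\sO_C$. This holds for general $g_2\in\fa$, hence $\fa_C\fa_C^{-1}\subset\m^3\sO_C$. By adjunction $\sO_{C_1}(-4E)=\omega_{C_1}$, so
\[Q'\fa_C^{-1}\subset H^0(\sO_{C_1}(-4E))=H^0(\omega_{C_1})\subset\omega_C=\sO_C .\]
Since $\fa_C$ is reflexive, it follows that $Q'\subset\fa$.

We compute the lengths. The sheaf $\sI(-E)$ is a quotient of a sum of copies of $\omega_{S_1}$, so $H^1(\sI(-E))=0$. The sheaf $\sI\otimes\sO_E$ has Euler characteristic $9$. It maps onto $\sI_{\Xi\cap E/E}(3)$ with kernel of finite length. The scheme $\Xi\cap E$ is the base scheme of our space of cubics, so it is a proper subscheme of a complete intersection of two cubics. By the Cayley--Bacharach theorem it imposes independent conditions on cubics. Hence $H^1(\sI\otimes\sO_E)=0$, and so $H^1(\sI)=0$. Therefore $\ell(Q/Q')=9$ and $\ell(B/Q)=10+w$. With $\alpha=\ell(Q/\fa)$ we have $d=10+w+\alpha$.

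For fixed $f$, the scheme $\Xi$ depends on at most $w$ parameters. Indeed a component of length $w_i$ at a du Val point has at most $w_i$ parameters, by Corollary~\ref{dv}. At a smooth point it has $w_i-1$ parameters by Brian\c con \cite{B}, plus one for its support on $E$. So \eqref{count} gives
\[\dim Y\le w+\alpha(9-\alpha)+d-10=2d+\alpha(8-\alpha)-20\le2d-4 .\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
We use Gaffney's theorem in the following form: if $\Hilb^d(\A^3)$ is irreducible, then every irreducible component of $H_0^d$ has dimension at least $2d-2$ (\cite{G}, Thm.~3.5; \cite{JK}, Prop.~2.7). By Theorem~\ref{T2} it applies for $d\le17$. Proposition~\ref{upper} then shows that a general ideal of any component has order one. So it defines a subscheme of a smooth surface. By \cite{B} such a subscheme is a limit of curvilinear ones. Hence the curvilinear locus is dense in $H^d_0$.

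For $d=18$ we recall Iarrobino's example. Take a general pencil of quartics as $W_4$, and let $W_3$ be the span of its six first derivatives. The pencil has $26$ parameters, and the cubic terms of the two generators have $2\cdot4$ more. We obtain a family of dimension $34=2\cdot18-2$ with Hilbert function $(1,3,6,6,2)$. It is disjoint from the curvilinear locus, which is irreducible of the same dimension. So $H_0^{18}$ is reducible.
\end{proof}

{\small
\begin{thebibliography}{99}
\bibitem{BHPV} W. Barth, K. Hulek, C. Peters, A. Van de Ven. \emph{Compact complex surfaces}, 2nd ed. Springer, 2004.
\bibitem{B} J. Brian\c con. Description de $\mathrm{Hilb}^n\mathbb C\{x,y\}$. \emph{Invent. Math.} 41 (1977).
\bibitem{CY} A. Craw, R. Yamagishi. Hilbert schemes of points on canonical surfaces. arXiv:2607.08913.
\bibitem{DJNT} T. Douvropoulos, J. Jelisiejew, B. I. U. N{\o}dland, Z. Teitler. The Hilbert scheme of 11 points in $\A^3$ is irreducible. arXiv:1701.03089.
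\bibitem{EL} G. Ellingsrud, M. Lehn. Irreducibility of the punctual quotient scheme of a surface. \emph{Ark. Mat.} 37 (1999).
\bibitem{F} J. Fogarty. Algebraic families on an algebraic surface. \emph{Amer. J. Math.} 90 (1968).
\bibitem{G} T. Gaffney. Multiple points, chaining and Hilbert schemes. \emph{Amer. J. Math.} 110 (1988).
\bibitem{GL} M. Graffeo, P. Lella. Components of the nested Hilbert scheme of few points. arXiv:2601.16765.
\bibitem{H} R. Hartshorne. Generalized divisors on Gorenstein curves and a theorem of Noether. \emph{J. Math. Kyoto Univ.} 26 (1986).
\bibitem{I} A. Iarrobino. Compressed algebras: Artin algebras having given socle degrees and maximal length. \emph{Trans. Amer. Math. Soc.} 285 (1984).
\bibitem{J} J. Jelisiejew. Open problems in deformations of Artinian algebras, Hilbert schemes and around. arXiv:2307.08777, updated 2026.
\bibitem{JK} J. Jelisiejew, H. Keneshlou. On construction of $k$-regular maps to Grassmannians via algebras of socle dimension two. arXiv:2112.14106.
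\bibitem{K} J. O. Kleppe. Families of Artinian and one-dimensional algebras. \emph{J. Algebra} 311 (2007). Numbering as in the preprint of January 2006.
\bibitem{La} R. Lazarsfeld. \emph{Positivity in algebraic geometry II}. Springer, 2004.
\bibitem{Li} J. Lipman. Adjoints of ideals in regular local rings. \emph{Math. Res. Lett.} 1 (1994).
\bibitem{NS} N. V. Ngo, K. \v Sivic. On varieties of commuting nilpotent matrices. \emph{Linear Algebra Appl.} 452 (2014).
\bibitem{Re} M. Reid. Young person's guide to canonical singularities. \emph{Proc. Sympos. Pure Math.} 46 (1987).
\bibitem{Z} X. Zheng. Irreducibility of the Hilbert schemes of points on surfaces with Kleinian singularities. \emph{Comm. Algebra} 51 (2023).
\end{thebibliography}}
\end{document}
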